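\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{subsection}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\Hb}{\mathbb{H}}
\newcommand{\Zb}{\mathbb{Z}}
\newcommand{\Qb}{\mathbb{Q}}
\newcommand{\Rb}{\mathbb{R}}
\newcommand{\Cb}{\mathbb{C}}
\newcommand{\Nb}{\mathbb{N}}
\newcommand{\Tb}{\mathbb{T}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Ec}{\mathcal{E}}
\newcommand{\Fc}{\mathcal{F}}
\newcommand{\Gc}{\mathcal{G}}
\newcommand{\Kc}{\mathcal{K}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Cl}{\mathrm{Cl}}
\newcommand{\Li}{\mathrm{Li}}
\newcommand{\ebf}{\mathbf{e}}

\begin{document}
\title[Independence of higher Green functions at CM points]{Transcendence and Independence of Higher Green Functions at CM points}
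\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The CM values of the higher Green functions of Gross and Zagier are known to be algebraic multiples of logarithms of algebraic numbers. We study linear relations of bounded length among these values, at points whose two coordinates have different CM fields. For large discriminants, the only such relations on a Galois orbit come from complex conjugation. In particular, all but finitely many of the values are transcendental. We also show that, with finitely many exceptions, the algebraic numbers in question generate the compositum of the two ring class fields, and we prove an analogue of Mazur's non-vanishing conjecture for them.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The theory of complex multiplication makes two assertions about the value of $j$ at a CM point: it lies in a ring class field, and it generates that field. For higher Green functions, the analogue of the first assertion was conjectured by Gross and Zagier and is now a theorem. This paper concerns the second assertion, and more generally the relations that the CM values can satisfy.

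\subsection{Questions and Results}
Let $\Gamma=\mathrm{PSL}_2(\Zb)$ and $Y=\Gamma\backslash\Hb$. For $r\in\Nb=\{1,2,\dots\}$, put
\begin{equation}\label{eq:G}
G_{r+1}(z,w):=-2\sum_{\gamma\in\Gamma}Q_r\big(C(z,\gamma w)\big),\qquad
C(z,w):=1+\frac{|z-w|^2}{2\Im(z)\Im(w)},
\end{equation}
where $Q_r$ is the Legendre function of the second kind. We extend $G_{r+1}$ linearly to divisors on $Y$. A weakly holomorphic form $f=\sum c(m)q^m\in M^!_{-2r}$ of level one determines a Hecke operator and a higher Green function
\begin{equation}\label{eq:Gf}
T_f:=\sum_{m\ge1}c(-m)m^rT_m,\qquad G_{r+1,f}(z,w):=G_{r+1}(z,T_f[w]).
\end{equation}

We call $P=(z,w)\in Y^2$ a \emph{big CM point of type $(d_1,d_2)$} if $z,w$ are CM points of discriminants $d_1,d_2$, and $d_1d_2$ is not a square. Such a point never lies on the singular locus of $G_{r+1,f}$. Write $E=\Qb(\sqrt{d_1},\sqrt{d_2})$, and let $H=E(j(z),j(w))$ be the compositum of the two ring class fields. Our starting point is the following theorem.

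\begin{thm}[Li \cite{Li23}, Bruinier--Li--Yang \cite{BLY}]\label{thm:Li}
Let $f\in M^!_{-2r}$ have integral Fourier coefficients. For every big CM point $P$ of type $(d_1,d_2)$, there are $\kappa\in\Nb$ and $\alpha\in H^\times$ with
\begin{equation}\label{eq:Li}
(d_1d_2)^{r/2}\,G_{r+1,f}(\sigma P)=\frac1\kappa\log|\sigma(\alpha)|\qquad\text{for all }\sigma\in\Gal(H/E).
\end{equation}
\end{thm}

This is Theorem 1.1 of \cite{Li23} if $r$ is even or one of the $d_i$ is fundamental. The remaining case is settled in \cite{BLY}.

Theorem \ref{thm:Li} does not exclude that $\alpha=1$, or that $\alpha$ lies in a small subfield of $H$. There is one evident source of coincidences. If $\iota z:=-\bar z$ and $\iota P:=(\iota z,\iota w)$, then $G_{r+1,f}(\iota P)=G_{r+1,f}(P)$. Our first result says that for large discriminants there is no other relation of bounded length.

\begin{thm}\label{thm:orbit}
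Let $0\neq f\in M^!_{-2r}$ have integral Fourier coefficients, and let $n\in\Nb$. There is a constant $D_0=D_0(f,n)$ with the following property. Let $P_1,\dots,P_n$ be big CM points of the same type $(d_1,d_2)$ with $d_1d_2>D_0$, such that $P_i\notin\{P_k,\iota P_k\}$ for $i\ne k$. Then
$$
1,\ G_{r+1,f}(P_1),\ \dots,\ G_{r+1,f}(P_n)
$$
are linearly independent over $\Qbar$. In particular, $G_{r+1,f}(P)$ is transcendental for all but finitely many big CM points $P$.
\end{thm}

The next result is the counterpart of the second assertion about $j$.

\begin{thm}\label{thm:field}
Let $f$ be as in Theorem \ref{thm:orbit}. For all but finitely many big CM points, every $\alpha\in H^\times$ that satisfies \eqref{eq:Li} for some $\kappa\in\Nb$ generates $H$ over $E$.
\end{thm}

The group $\Cl(d_1)\times\Cl(d_2)$ permutes the big CM points of type $(d_1,d_2)$ simply transitively. Although a character sum over this group has unbounded length, we can show that many such sums are non-zero. Let $\omega(\chi)$ be the number of primes dividing the order of a character $\chi$.

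\begin{thm}\label{thm:char}
Let $f$ and $n$ be as in Theorem \ref{thm:orbit}. For all but finitely many big CM points $P$, the sum
\begin{equation}\label{eq:char}
\sum_{\sigma\in\Cl(d_1)\times\Cl(d_2)}\chi(\sigma)\,G_{r+1,f}(\sigma P)
\end{equation}
is transcendental for every character $\chi$ with $2^{\omega(\chi)}\,\#\ker\chi\le n$.
\end{thm}

\begin{cor}\label{cor:mazur}
Fix $f$ as above, a prime $p$, and negative discriminants $d,d_2$ whose product is not a square. Let $d_1=dp^{2a}$ with $a$ sufficiently large. Then \eqref{eq:char} is transcendental for every $\chi$ that does not factor through $\Cl(dp^{2a-2})\times\Cl(d_2)$.
\end{cor}

The corresponding non-vanishing statement for Heegner points is Mazur's conjecture, for which see \cite{Cornut,Vatsal}. Finally, the weight and the discriminants may vary as well. Call two points of $Y^2$ \emph{$B$-related} if their first coordinates, and likewise their second coordinates, are linked by an isogeny of degree at most $B$. Here we allow applying $\iota$ to one of the two points, and interchanging its coordinates.

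\begin{thm}\label{thm:general}
Let $f_l\in M^!_{-2r_l}$, $1\le l\le\ell$, be linearly independent forms with $r_l\in\Nb$ and integral Fourier coefficients, and let $n\in\Nb$. There are constants $B$ and $D_0$ with the following property. Let $P_1,\dots,P_n$ be big CM points, no two of which are $B$-related, and each of which has a coordinate of discriminant less than $-D_0$. Then $1$ and the $\ell n$ numbers $G_{r_l+1,f_l}(P_i)$ are linearly independent over $\Qbar$.
\end{thm}

\begin{rmk}
Some condition on isogenies is necessary in Theorem \ref{thm:general}, because $G_{r+1,f}(T_p[z],w)=G_{r+1,f}(z,T_p[w])$. The constant $B$ is effective. Our proof does not give an effective $D_0$.
\end{rmk}

Earlier work has concentrated on algebraicity. The conjecture goes back to \cite{GZ86,GKZ87}, and cases of it were proved by Zhang \cite{Zhang}, Mellit \cite{Mellit}, Viazovska \cite{Via}, and Bruinier, Ehlen and Yang \cite{BEY}. Brown and Fonseca \cite{BF} interpreted it motivically. More recently, Du \cite{Du} has studied the underlying relations among Heegner cycles in the Chow group, Sakharova \cite{Sa} Mellit's complex refinement, and Bordignon and Hassan \cite{BH} a $p$-adic analogue. If all the $c(-m)$ are non-negative, then $G_{r+1,f}$ is negative everywhere, and a single CM value is transcendental by Theorem \ref{thm:Li} and the Hermite--Lindemann theorem. This positivity is not available for general $f$, and it gives no information about independence or about the field $E(\alpha)$.

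The closest analogues of our results are the theorems of Pila and Tsimerman on multiplicative relations among singular moduli \cite{PT17} and on the independence of CM points in elliptic curves \cite{PT22}. See also \cite{RS,Kuhne}.

\subsection{General Proof Strategy}
We use the method of Pila and Zannier \cite{PZ,Pila11}. Suppose for simplicity that $G=G_{r+1,f}$ vanishes at $P$. Then $\alpha\bar\alpha=1$, and conjugating this equation gives
\begin{equation}\label{eq:sketch}
G(\sigma P)+G(\sigma\iota P)=0\qquad\text{for all }\sigma\in\Gal(H/E).
\end{equation}
For a longer relation with algebraic coefficients, Baker's theorem yields a similar identity. Thus a set that is definable in an o-minimal structure contains many quadratic points. By the Pila--Wilkie theorem it contains a semi-algebraic arc, and it remains to understand identities such as \eqref{eq:sketch} along an arc. Here one meets three difficulties.
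\begin{itemize}
\item The function $G$ is not holomorphic, and it is not algebraic in $j$ and $\bar j$. The relations therefore do not define algebraic subvarieties of a power of $Y$.
\item The arc is real. It can lie on a geodesic, where the holomorphic and anti-holomorphic parts of a single term interact.
\item The terms can be linked along the arc by isogenies of uncontrolled degree.
\end{itemize}

\subsection{Ideas}
Ring class fields of different quadratic fields are almost disjoint, a fact also exploited in \cite{RS,Kuhne}. We can therefore let $\sigma$ move the points of one CM field only, and every term becomes a function of one variable.

As in Mellit's thesis \cite{Mellit}, such a function is a sum of two Eichler integrals of meromorphic modular forms. Along an arc, we remove the integrals by a linear differential operator with algebraic coefficients. Pila's Ax--Lindemann theorem with derivatives \cite{Pila13} then separates the isogeny classes. The contribution of each class solves a linear differential equation with algebraic coefficients, so it can branch only at finitely many points. The logarithmic singularities of a Green function, on the other hand, come in infinite orbits. They must therefore cancel, and this is Proposition \ref{prop:arc}. It holds for all arcs, geodesic or not.

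A count of sublattices shows that such a cancellation already takes place among terms linked by isogenies of bounded degree (Lemma \ref{lemma:cluster}). We then rule it out by looking at the singularities of largest conductor (Lemmas \ref{lemma:free} and \ref{lemma:average}).

\subsection{Outlook and Organization}
The method has clear limits. It does not treat points whose coordinates have the same CM field. It does not determine all relations on a Galois orbit, since $n$ is fixed. It also leaves untouched two deeper problems discussed in \cite{Li23}, namely algebraicity on general orthogonal Shimura varieties and the non-degeneracy of the height pairing on Heegner cycles.

Sections \ref{sec:prelim} and \ref{sec:func} contain the required facts about CM points and Green functions. The main work is in section \ref{sec:rel}, and the theorems are deduced in section \ref{sec:pfs}.

\section{Preliminary}\label{sec:prelim}

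We view $\Qbar$ inside $\Cb$ and write $\ebf(x)=e^{2\pi ix}$. Let $\Fc\subset\Hb$ be the closed standard fundamental domain. A point $w\in Y$ is identified with the homothety class of the lattice $\Lambda_w=\Zb+\Zb w$.

\subsection{Isogenies and Hecke Operators}
The group $\Gc:=\mathrm{PGL}_2(\Qb)$ acts on $\Hb$ by isometries, where a matrix of negative determinant acts by $z\mapsto(a\bar z+b)/(c\bar z+d)$. We have $\Gc=\Gc^+\sqcup\iota\Gc^+$, with $\Gc^+$ the orientation preserving subgroup. For $g\in\Gc$, let $\deg g$ be the absolute value of the determinant of a primitive integral representative. If $\deg g=N$, then $\Gamma_g:=\Gamma\cap g^{-1}\Gamma g$ has index $\psi(N)=N\prod_{p\mid N}(1+1/p)$ in $\Gamma$, and $N\le\psi(N)\le N^2$.

For $z,z'\in Y$, write $z\sim_Nz'$ if there is a cyclic isogeny of degree $N$ between them. Equivalently, the $N$-th modular polynomial vanishes at $(j(z),j(z'))$. Note that $z\sim_1z'$ means $z=z'$.

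The operator $T_m$ sends $[w]$ to the sum of the classes of the sublattices of index $m$ in $\Lambda_w$. Let $\Tb:=\bigoplus_{m\geq1}\Rb T_m$. Since $T_mT_{m'}$ equals $T_{mm'}$ plus terms of smaller index, $\Tb$ is an integral domain. The operators $T^{\mathrm{cyc}}_N$, in which only sublattices with cyclic quotient are counted, form a second basis of $\Tb$.

A subset of $\Gamma$ that is a union of cosets of a finite index subgroup has a well-defined density.

\begin{lemma}\label{lemma:density}
Let $\xi,w\in\Hb$, and let $g\in\Gc$ have degree $N$. Then $\{\gamma\in\Gamma:g\gamma\xi\in\Gamma w\}$ has density at most $7/\sqrt N$.
\end{lemma}

\begin{proof}
After replacing $(g,w)$ by $(\iota g,\iota w)$ if necessary, we have $g\in\Gc^+$. The $\psi(N)$ cosets $\Gamma_g\gamma$ correspond to the sublattices of $\Lambda_\xi$ with cyclic quotient of order $N$. We have to count those homothetic to $\Lambda_w$. On the group $\{\lambda\in\Cb:\lambda\Lambda_w\subset\Lambda_\xi\}$, which has rank at most $2$, the index is a positive definite integral quadratic form. If the rank is at most $1$, it represents $N$ at most twice. If the rank is $2$, write it as a reduced form $ax^2+bxy+cy^2$. A representation of $N$ has $y^2\le4N/3$, and each $y$ allows at most two values of $x$. So there are at most $7\sqrt N$ representations.
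\end{proof}

\subsection{CM Points}
For an imaginary quadratic field $K$, let $K^{\mathrm{rc}}$ be the union of its ring class fields and $\Cc_K:=\Gal(K^{\mathrm{rc}}/K)$. This group acts on the points of $Y$ with CM by $K$ through $j(\tau z)=\tau j(z)$, and preserves the relations $\sim_N$. On the points of discriminant $d$, it acts through a simply transitive action of $\Cl(d)$.

Conjugation by $\rho\in\Gal(\Qbar/\Qb)$ is the identity on $\Cc_K$ if $\rho$ is trivial on $K$, and is inversion otherwise. As $j(\iota z)=\overline{j(z)}$, it follows that
\begin{equation}\label{eq:dihedral}
\iota\tau z=\tau^{-1}\iota z.
\end{equation}
By genus theory and Siegel's theorem, we have for every $\epsilon>0$ and every power $e$ of $2$
\begin{equation}\label{eq:siegel}
\#\Cl(d)[2]\ll_\epsilon|d|^\epsilon,\qquad \#\Cl(d)^e\gg_{e,\epsilon}|d|^{1/2-\epsilon}.
\end{equation}
Here and below, a superscript $e$ denotes the subgroup of $e$-th powers.

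\begin{lemma}\label{lemma:galois}
Let $K,K_1,\dots,K_m$ be distinct imaginary quadratic fields and $e=2^{m+1}$. Every element of $\Cc_K^e$ is the restriction of an automorphism of $\Qbar$ that is trivial on $K_1^{\mathrm{rc}},\dots,K_m^{\mathrm{rc}}$.
\end{lemma}

\begin{proof}
Let $\tau\in\Gal(\Qbar/K)$. Then $\sigma_0:=\tau^2$ is trivial on every quadratic field. Choose $\rho_i$ trivial on $K_i$ and non-trivial on $K$, and set $\sigma_i:=\sigma_{i-1}\rho_i\sigma_{i-1}^{-1}\rho_i^{-1}$. By induction, $\sigma_i$ is trivial on every quadratic field and on $K_1^{\mathrm{rc}},\dots,K_i^{\mathrm{rc}}$, and it agrees with $\sigma_{i-1}^2$ on $K^{\mathrm{rc}}$. So $\sigma_m$ restricts to $\tau^e$.
\end{proof}

\begin{lemma}\label{lemma:free}
Let $w_1,\dots,w_k\in Y$ be distinct CM points of the same discriminant. If $T^{(1)},\dots,T^{(k)}\in\Tb$ satisfy $\sum_iT^{(i)}[w_i]=0$, then all the $T^{(i)}$ are zero.
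\end{lemma}

\begin{proof}
Suppose not, and let $M$ be the largest index for which $T_M$ occurs in some $T^{(i)}$. Write $\Oc_c$ for the order of conductor $c$ in the CM field, and let $c$ be the conductor of the lattices $\Lambda_i:=\Lambda_{w_i}$. A sublattice of index $m$ in $\Lambda_i$ is stable under $m\Oc_c$, so its conductor divides $mc$. Points of conductor $Mc$ can therefore arise only from the terms $T_M[w_i]$.

Every lattice in the CM field is locally principal over its own order. The local generators of $\Lambda_i$ span over $\Oc_{Mc}$ a sublattice of index $M$ and conductor $Mc$. So each $T_M[w_i]$ contains a point of conductor $Mc$. Conversely, let $\Lambda'\subset\Lambda_i$ have index $M$ and conductor $Mc$. Then $[\Oc_c\Lambda':\Lambda']=M$, so $\Lambda_i=\Oc_c\Lambda'$, and the class of $\Lambda'$ determines $i$. Hence the points of conductor $Mc$ do not cancel, which is a contradiction.
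\end{proof}

\subsection{Results from Transcendence Theory}
We need three results from the literature. The first is a special case of Baker's theorem \cite[Theorem 2.1]{Baker}.

\begin{thm}\label{thm:baker}
If $\eta_1,\dots,\eta_k$ are multiplicatively independent positive real algebraic numbers, then $1,\log\eta_1,\dots,\log\eta_k$ are linearly independent over $\Qbar$.
\end{thm}

Let $\beta_i>0$ and $c_i$ be algebraic numbers. By expressing the $\beta_i$ in a basis of the group they generate, we obtain
\begin{equation}\label{eq:baker}
\sum_ic_i\log\beta_i\in\Qbar\quad\Longrightarrow\quad\sum_ic_i\otimes\beta_i=0\ \text{ in }\ \Qbar\otimes_\Zb\Qbar^\times.
\end{equation}

The second is the one variable case of \cite[Theorem 1.1]{Pila13}.

\begin{thm}\label{thm:pila}
Let $x_1,\dots,x_s$ be non-constant algebraic functions of $x$ that are holomorphic on a disc and map it into $\Hb$. Suppose $x_k\ne gx_l$ for all $k\neq l$ and $g\in\Gc^+$. Then the $3s$ functions $j(x_k),j'(x_k),j''(x_k)$ are algebraically independent over $\Cb(x)$.
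\end{thm}

The word \emph{definable} will refer to the o-minimal structure $\Rb_{\mathrm{an},\exp}$. The restriction of $j$ to $\Fc$ is definable. We say that a point of $\Rb^m$ is \emph{quadratic of height at most $X$} if each of its coordinates is a root of a non-zero integral polynomial of degree at most $2$ with coefficients bounded by $X$. The third result is the following form of the Pila--Wilkie theorem \cite{PW}. It is obtained by applying \cite[Corollary 7.2]{HP} to the graph of $\pi$.

\begin{thm}\label{thm:count}
Let $(Z_a)_a$ be a definable family of subsets of $\Rb^m$, let $\pi:\Rb^m\to\Rb^2$ be a coordinate projection, and let $\epsilon>0$. There is a constant $c$, independent of $a$ and $X\geq1$, with the following property. If $\pi$ takes more than $cX^\epsilon$ values on the quadratic points of $Z_a$ of height at most $X$, then there is a real-analytic semi-algebraic map $u:(0,1)\to Z_a$ with $\pi\circ u$ non-constant.
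\end{thm}

\section{Functions}\label{sec:func}

\subsection{Green Functions in One Variable}
Let $\Ec_r$ be the real vector space spanned by the functions $z\mapsto G_{r+1}(gz,w)$ with $g\in\Gc$ and $w\in\Hb$. Each $\Psi\in\Ec_r$ has the form
\begin{equation}\label{eq:Psi}
\Psi(z)=-2\sum_{\xi\in\Hb}a(\xi)\,Q_r(C(z,\xi)),
\end{equation}
where $a$ is invariant under a finite index subgroup of $\Gamma$ and is supported on finitely many of its orbits. The function $a$ can be read off from the logarithmic singularities of $\Psi$, and we call it the \emph{divisor} of $\Psi$. Thus $\Psi=0$ if and only if $a=0$.

The Laplacian $y^2(\partial_x^2+\partial_y^2)$ acts on $\Ec_r$ by $r(r+1)$, so the sum $\Ec:=\sum_{r\ge1}\Ec_r$ is direct. A \emph{pole} of an element of $\Ec$ is a point in the support of the divisor of one of its components.

From \eqref{eq:G}, we see that $G_{r+1}(z,T[w])$ is symmetric in $z$ and $w$ for all $T\in\Tb$, and is unchanged when $\iota$ is applied to both.

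\begin{lemma}\label{lemma:average}
Let $0\ne T\in\Tb$. Suppose that
$$
\sum_ic_i\,G_{r+1}(g_iz,T[w_i])=0\quad\text{in }\Ec_r,
$$
where the sum is finite, $c_i\in\Rb$, $g_i\in\Gc^+$, and the $w_i\in Y$ are CM points of the same discriminant. Then for each $w\in Y$, the sum of the $c_i$ with $w_i=w$ and $\deg g_i=1$ is zero.
\end{lemma}

\begin{proof}
Average the identity over the action of $\Gamma$ on $z$. With $N_i=\deg g_i$, the $i$-th term becomes $c_i\psi(N_i)^{-1}G_{r+1}(z,T^{\mathrm{cyc}}_{N_i}T[w_i])$. Hence
$$
\sum_wT^{(w)}T[w]=0,\qquad T^{(w)}:=\sum_{w_i=w}c_i\psi(N_i)^{-1}T^{\mathrm{cyc}}_{N_i}.
$$
Lemma \ref{lemma:free} gives $T^{(w)}T=0$, so $T^{(w)}=0$. Now take the coefficient of $T_1^{\mathrm{cyc}}$.
\end{proof}

\subsection{Eichler Integrals}
The following description of Green functions is essentially in \cite{Mellit}, see also \cite{BF}. We derive the form that we need. Put
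$$
k_r(\zeta;z,z^*):=\left(\frac{(\zeta-z)(\zeta-z^*)}{z-z^*}\right)^r,\qquad
\mu_r(\zeta;\xi):=\left(\frac{\xi-\bar\xi}{(\zeta-\xi)(\zeta-\bar\xi)}\right)^{r+1}.
$$
For $z\ne\xi$ in $\Hb$, let $s$ be the M\"obius function of $\zeta$ that takes the values $1,-1,\infty$ at $z,\bar z,\bar\xi$. Its value at $\xi$ is $C=C(z,\xi)$, and
$$
k_r(\zeta;z,\bar z)\mu_r(\zeta;\xi)\,d\zeta=\frac{(s^2-1)^r}{2^r(s-C)^{r+1}}\,ds.
$$
Schl\"afli's integral for $Q_r$ and Rodrigues' formula for the Legendre polynomial $\mathrm{P}_r$ now give
\begin{align}
\int_{\bar z}^zk_r(\zeta;z,\bar z)\mu_r(\zeta;\xi)\,d\zeta&=-2Q_r(C(z,\xi)),\label{eq:schlafli}\\
\operatorname*{Res}_{\zeta=\xi}\,k_r(\zeta;z,\bar z)\mu_r(\zeta;\xi)\,d\zeta&=\mathrm{P}_r(C(z,\xi)),\label{eq:residue}
\end{align}
where the path of integration is $-1\le s\le1$.

For $\Psi\in\Ec_r$ as in \eqref{eq:Psi}, set
$$
F_\Psi(\zeta):=\sum_\xi a(\xi)\mu_r(\zeta;\xi),\qquad
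J_\Psi(z):=\int^zk_r(\zeta;z,\bar z)F_\Psi(\zeta)\,d\zeta.
$$
The function $F_\Psi$ is a finite combination of Petersson's elliptic Poincar\'e series. The series converges normally away from the poles of $\Psi$, and defines a meromorphic modular form of weight $2r+2$ on a finite index subgroup of $\Gamma$ that vanishes at the cusps (see \cite{BF}). Hence $F_\Psi/(j')^{r+1}$ is algebraic over $\Cb(j)$.

The function $J_\Psi$ is defined locally away from the poles, up to a rational function of $z$ and $\bar z$. We write $\equiv$ for equality up to such a function, and extend $\Psi\mapsto J_\Psi$ linearly to $\Ec$.

\begin{lemma}\label{lemma:eichler}
For $\Psi\in\Ec$ and $g\in\Gc^+$, we have locally away from the poles
$$
\Psi(z)\equiv J_\Psi(z)+J_{\Psi\circ\iota}(\iota z),\qquad J_\Psi(gz)\equiv J_{\Psi\circ g}(z).
$$
\end{lemma}

\begin{proof}
We may assume $\Psi\in\Ec_r$. The second formula follows from the substitution $\zeta\mapsto g\zeta$, since $k_r\mu_r\,d\zeta$ is invariant under the simultaneous action of $g$ on $\zeta,z,\xi$.

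For the first, let $U\subset\Hb$ be a small disc with center $b$ whose closure contains no pole. Let $V$ be the finite dimensional space of functions on $U$ spanned by the coefficients of the polynomial $\zeta\mapsto k_r(\zeta;z,\bar z)$. Deform the path in \eqref{eq:schlafli} so that it runs from $\bar z$ to $\bar b$, then to $b$ along a path independent of $z$, and then to $z$. The middle part lies in $V$. Under $\zeta\mapsto-\zeta$, the first part becomes
$$
\int_{\iota b}^{\iota z}k_r(\zeta;\iota z,\overline{\iota z})\mu_r(\zeta;\iota\xi)\,d\zeta.
$$
Multiply by $a(\xi)$ and sum over $\xi$. The first and third parts converge to $J_{\Psi\circ\iota}(\iota z)$ and $J_\Psi(z)$, and the total converges to $\Psi(z)$. So the sum of the middle parts converges as well, and its limit lies in $V$.
\end{proof}

\subsection{Definability}
We need definability in both variables, since the second coordinate of a CM point will be a parameter that may approach the cusp.

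\begin{lemma}\label{lemma:definable}
The restriction of $G_{r+1}$ to $\{(z,w)\in\Fc^2:j(z)\ne j(w)\}$ is definable.
\end{lemma}

\begin{proof}
Write $z=x+iy$ and $w=u+iv$. On the compact part $y,v\le2$, the function is a finite sum of elementary terms from \eqref{eq:G}, plus a function that is real-analytic on a neighborhood. By symmetry, it remains to treat the part where $y\ge2$ and $y\ge v$. Write $G_{r+1}=-2(A+A')$, where $A$ is the sum over the translations in $\Gamma$.

For $y>v$, one has the classical expansion (see \cite[Lemma 5.1]{Iwaniec})
$$
A=\frac{2\pi}{2r+1}\frac{v^{r+1}}{y^{r}}+2\pi\sqrt{yv}\sum_{m\ne0}K_{r+\frac12}(2\pi|m|y)I_{r+\frac12}(2\pi|m|v)\ebf(m(x-u)).
$$
The Bessel functions here are elementary. Therefore $A$ is a linear combination of $v^{r+1}y^{-r}$ and the functions
$$
y^{-k}v^{-l}\,\Re\,\Li_{k+l+1}(\ebf(z-w)),\quad y^{-k}v^{-l}\,\Re\,\Li_{k+l+1}(\ebf(z-\bar w)),\qquad0\le k,l\le r.
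$$
By continuity this remains true for $y=v$. The function $\Li_m(t)$ continues analytically across the unit circle away from $t=1$. Near $t=1$ it is a holomorphic function plus a constant multiple of $(\log t)^{m-1}\log(1-t)$. So it is definable on $\{|t|\le1,\ t\ne1\}$, and $A$ is definable.

Next consider $A'$ on the region $y\ge3/2$, $v\ge3/4$. If $\gamma$ is not a translation, then $\Im\gamma w\le4/3$, so $C(z,\gamma w)$ stays away from $1$. The bound $Q_r(C)\ll C^{-r-1}$ then gives
$$
A'\ll y^{-r}\sum_{\gamma}\Im(\gamma w)^{r+1}\ll1,
$$
where $\gamma$ runs over the non-trivial cosets modulo translations. Thus $A'$ is bounded, periodic in $x$ and $u$, and an eigenfunction of both Laplacians. Its Fourier expansion is consequently $\sum_{m,m'}b_{m,m'}W_m(y)W_{m'}(v)\ebf(mx+m'u)$, where
$$
W_0(y)=y^{-r},\qquad W_m(y)=e^{-2\pi|m|y}\sum_{k=0}^r\frac{(r+k)!}{k!\,(r-k)!}(4\pi|m|y)^{-k}\quad(m\ne0).
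$$
Evaluation at $(y,v)=(3/2,3/4)$ shows that $b_{m,m'}\ll e^{3\pi|m|+3\pi|m'|/2}$. Hence $A'=\sum_{0\le k,l\le r}y^{-k}v^{-l}h_{k,l}(\ebf(z),\ebf(w))$, with $h_{k,l}$ real-analytic on the open polydisc of radii $e^{-3\pi}$ and $e^{-3\pi/2}$. The region $y\ge2$, $v\ge\sqrt3/2$ maps into a compact subset of this polydisc, so $A'$ is definable too.
\end{proof}

\section{Relations along Arcs and on Galois Orbits}\label{sec:rel}

In this section, we show that a relation on a large Galois orbit forces an identity between functions on $\Hb$.

\subsection{Semi-algebraic Arcs}

\begin{prop}\label{prop:arc}
Let $\Psi_0,\dots,\Psi_n\in\Ec$, and let $u_0,\dots,u_n:(0,1)\to\Hb$ be real-analytic semi-algebraic maps such that $u_i$ avoids the poles of $\Psi_i$. Suppose that $u_0$ is non-constant and that $\sum_i\Psi_i(u_i(t))$ is constant. Then
\begin{equation}\label{eq:arc}
\sum_{(i,g):\ u_i=gu_0}\Psi_i\circ g=0\quad\text{in }\Ec,
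\end{equation}
where $i$ runs over $0,\dots,n$ and $g$ over $\Gc$.
\end{prop}

\begin{rmk}\label{rmk:two}
An orientation preserving isometry is determined by its effect on a non-constant arc. So each $i$ occurs in \eqref{eq:arc} with at most one $g\in\Gc^+$ and at most one $g\in\iota\Gc^+$. Both can occur only if $u_0$ runs along the axis of a reflection in $\Gc$.
\end{rmk}

\begin{proof}
Choose representatives $x_1=u_0,x_2,\dots,x_s$ for the $\Gc^+$-orbits of the non-constant maps among the $u_i$ and $\iota u_i$. Fix $t_0$ with $u_0'(t_0)\ne0$. Apply Lemma \ref{lemma:eichler} near $t_0$ to each term with $u_i$ non-constant, and collect the terms in each orbit. We obtain $\Phi_1,\dots,\Phi_s\in\Ec$, with $\Phi_k$ having no pole on $x_k$, such that
\begin{equation}\label{eq:collected}
\sum_{k=1}^sJ_{\Phi_k}(x_k(t))\ \text{ is an algebraic function of }t.
\end{equation}
The function $\Phi_1$ is the left hand side of \eqref{eq:arc}. Indeed, for $g\in\Gc^+$, a relation $u_i=gu_0$ contributes $\Psi_i\circ g$, and a relation $\iota u_i=gu_0$ contributes $\Psi_i\circ\iota g$.

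We now complexify $t$, and use $x=u_0(t)$ as a holomorphic coordinate near $b:=u_0(t_0)$. Let $\partial=d/dx$, and let $\Kc$ be the field of germs of meromorphic functions at $b$ that are algebraic over $\Cb(x)$. The functions $x_k(t)$ and $\overline{x_k(t)}$ extend to elements $x_k$ and $x_k^*$ of $\Kc$, with $x_1=x$. If $F_{k,r}$ is the modular form attached to the component of $\Phi_k$ in $\Ec_r$, then the $k$-th term of \eqref{eq:collected} extends to
\begin{equation}\label{eq:Theta}
\Theta_k=\sum_r\int_{x_k(b)}^{x_k}k_r(\zeta;x_k,x_k^*)F_{k,r}(\zeta)\,d\zeta=\sum_r\sum_{\nu=0}^{2r}R_{k,r,\nu}\,I_{k,r,\nu}.
\end{equation}
Here $R_{k,r,\nu}\in\Kc$ and $I_{k,r,\nu}=\int_{x_k(b)}^{x_k}\zeta^\nu F_{k,r}(\zeta)d\zeta$. By \eqref{eq:collected}, we have $\sum_k\Theta_k\in\Kc$.

Let $\Kc_k$ be the field of germs that are algebraic over $\Kc(j(x_k),j'(x_k),j''(x_k))$. It is stable under $\partial$, because $j'''\in\Cb(j,j',j'')$, and it contains $\partial I_{k,r,\nu}$. Using a Wronskian, choose a monic operator $L\in\Kc[\partial]$ that annihilates the finitely many $R_{k,r,\nu}$. When $L\Theta_k$ is expanded by the Leibniz rule, the undifferentiated integral $I_{k,r,\nu}$ has coefficient $LR_{k,r,\nu}=0$. Hence $L\Theta_k\in\Kc_k$ for every $k$.

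It follows that $L\Theta_1$ lies both in $\Kc_1$ and in the compositum of $\Kc,\Kc_2,\dots,\Kc_s$. By Theorem \ref{thm:pila}, these two fields are algebraically independent over $\Kc$. Therefore
\begin{equation}\label{eq:ode}
L\Theta_1=\phi\quad\text{for some }\phi\in\Kc.
\end{equation}

Let $\Sigma\subset\Cb$ be a finite set outside which all branches of $\phi$, of the $R_{1,r,\nu}$ and of the coefficients of $L$ are holomorphic. Pick a point $b'\notin\Sigma$ of the arc $u_0$ close to $b$. As a solution of the linear differential equation \eqref{eq:ode}, the germ of $\Theta_1$ at $b'$ continues along every path in $\Cb\setminus\Sigma$. It is unchanged along loops that are contractible in $\Cb\setminus\Sigma$.

Let $a_r$ be the divisor of the component of $\Phi_1$ in $\Ec_r$, and let $\xi\notin\Sigma$ be a pole of $\Phi_1$. Take a loop in $\Hb$ that runs from $b'$ to a point near $\xi$, circles $\xi$ once, and returns the same way, avoiding $\Sigma$ and all poles of $\Phi_1$. This loop is contractible in $\Cb\setminus\Sigma$, so it preserves $\Theta_1$ and the $R_{1,r,\nu}$. On the other hand, it adds $2\pi i\operatorname{Res}_\xi\zeta^\nu F_{1,r}(\zeta)d\zeta$ to $I_{1,r,\nu}$. Restricting to real $t$ and using \eqref{eq:residue} and \eqref{eq:Theta}, we conclude that
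$$
\sum_ra_r(\xi)\,\mathrm{P}_r\big(C(u_0(t),\xi)\big)=0
$$
for all $t$ in an interval. The Legendre polynomials are linearly independent and some $a_r(\xi)$ is non-zero, so $C(u_0(t),\xi)$ is constant. In other words, $u_0$ lies on a hyperbolic circle with center $\xi$. This can happen for at most one $\xi$.

Thus $\Phi_1$ has only finitely many poles. Its set of poles is invariant under a finite index subgroup of $\Gamma$, so it is empty and $\Phi_1=0$.
\end{proof}

\subsection{Bounding the Degrees}

\begin{lemma}\label{lemma:cluster}
For $m,M\in\Nb$, there is an effective constant $B(m,M)$ with the following property. Let $\Psi_1,\dots,\Psi_{m'}\in\Ec$, $m'\le m$, be $\Gamma$-invariant, each with at most $M$ poles modulo $\Gamma$. Let $g_1=1,g_2,\dots,g_{m'}\in\Gc$ satisfy $\sum_k\Psi_k\circ g_k=0$. Then there is a set $S$ of indices containing $1$ such that
$$
\sum_{k\in S}\Psi_k\circ g_k=0,\qquad\deg g_k\le B(m,M)\ \text{ for all }k\in S.
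$$
\end{lemma}

\begin{proof}
Put $B_1=1$ and $B_{\nu+1}=(7mMB_\nu^{2m})^2$. We start with $S=\{1\}$ and add one index at a time. Suppose that $S$ has $\nu$ elements, all with $\deg g_k\le B_\nu$, and that $\Phi:=\sum_{k\in S}\Psi_k\circ g_k$ is non-zero. Let $\xi$ be a pole of $\Phi$.

The function $\Phi$ is invariant under $\Gamma':=\bigcap_{k\in S}\Gamma_{g_k}$, which has density at least $B_\nu^{-2m}$ in $\Gamma$. For each $\gamma\in\Gamma'$, the point $\gamma\xi$ is a pole of $\Phi$. Since the full sum vanishes, $g_k\gamma\xi$ is then a pole of $\Psi_k$ for some $k\notin S$. Lemma \ref{lemma:density} gives
$$
B_\nu^{-2m}\le\sum_{k\notin S}\frac{7M}{\sqrt{\deg g_k}}.
$$
So some $k\notin S$ has $\deg g_k\le B_{\nu+1}$, and we add it to $S$. The process ends after fewer than $m$ steps, and we can take $B(m,M)=B_m$.
\end{proof}

\subsection{Galois Orbits}

\begin{prop}\label{prop:main}
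Let $n,M,R\in\Nb$, let $e$ be a power of $2$, and put $B=B(2n+2,M)$. There is a constant $D_1$ with the following property.

Let $z_0,\dots,z_n\in Y$ have CM by the same field $K$. Suppose that the discriminant $d$ of $z_0$ is maximal among theirs in absolute value, and that $|d|>D_1$. Let
\begin{equation}\label{eq:family}
\Psi_i(z)=\sum_{r=1}^R\sum_{k=1}^Mc_{i,r,k}\,G_{r+1}(z,w_{i,k}),\qquad0\le i\le n,
\end{equation}
where $c_{i,r,k}\in\Rb$ and no $w_{i,k}$ has CM by $K$. Suppose that $\sum_i\Psi_i(\tau z_i)$ is independent of $\tau\in\Cc_K^e$.

Then there are a set $S\subset\{0,\dots,n\}$ containing $0$ and elements $g_i\in\Gc^+$ for $i\in S$, with $g_0=1$, such that
$$
\sum_{i\in S}\Psi_i\circ g_i=0,\qquad\deg g_i\le B,\qquad z_0\sim_{\deg g_i}z_i.
$$
\end{prop}

\begin{proof}
Let $c$ be the common value of the sums. Let $\Pi$ be the set of pairs $(i,N)$ with $N\le B$ and $z_0\not\sim_Nz_i$. Consider the set $Z$ of all $(u_0,\dots,u_n)\in\Fc^{n+1}$ that satisfy the following conditions.
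\begin{enumerate}
\item We have $j(u_i)\ne j(w_{i,k})$ for all $i,k$, and $\sum_i\Psi_i(u_i)=c$.
\item We have $u_0\not\sim_Nu_i$ for all $(i,N)\in\Pi$.
\item We have $\iota u_0\not\sim_Nu_i$ for all $0\le i\le n$ and $N\le B$.
\end{enumerate}
There are finitely many possibilities for $\Pi$. By Lemma \ref{lemma:definable}, the set $Z$ belongs to a definable family that depends only on $n,M,R$. Its parameters are $\Pi$, $c$, the $c_{i,r,k}$ and the $w_{i,k}\in\Fc$.

For $\tau\in\Cc_K^e$, choose $u(\tau)\in\Fc^{n+1}$ representing $(\tau z_0,\dots,\tau z_n)$. Its entries are roots of reduced binary quadratic forms whose discriminants are at most $|d|$ in absolute value. So $u(\tau)$, viewed in $\Rb^{2n+2}$, is quadratic of height at most $2|d|$. It satisfies (1) by hypothesis, and (2) because $\tau$ preserves $\sim_N$.

Suppose $u(\tau)$ violates (3), say $\iota\tau z_0\sim_N\tau z_i$. Applying $\tau^{-1}$ and \eqref{eq:dihedral} gives $\iota\tau^2z_0\sim_Nz_i$. This confines $\tau^2z_0$ to a set of at most $(n+1)B^3$ points. It therefore confines the image of $\tau$ in $\Cl(d)$ to a set of at most $(n+1)B^3\,\#\Cl(d)[2]$ elements.

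By \eqref{eq:siegel}, the coordinate $u_0$ takes at least $|d|^{1/3}$ values on the points $u(\tau)$ that lie in $Z$, provided $D_1$ is large. We apply Theorem \ref{thm:count} with $\epsilon=1/4$ and enlarge $D_1$ once more. This produces a real-analytic semi-algebraic arc $(u_0(t),\dots,u_n(t))$ in $Z$ with $u_0$ non-constant.

Proposition \ref{prop:arc} now gives the identity \eqref{eq:arc}. It has at most $2n+2$ terms, and one of them is indexed by $(i,g)=(0,1)$. By Lemma \ref{lemma:cluster}, this term belongs to a vanishing subsum in which every $g$ has degree at most $B$. Let $(i,g)$ occur in this subsum, so that $u_i=gu_0$. Condition (3) forces $g\in\Gc^+$, and hence each $i$ occurs at most once by Remark \ref{rmk:two}. Condition (2) forces $(i,\deg g)\notin\Pi$, which means $z_0\sim_{\deg g}z_i$.
\end{proof}

The proposition also applies with fewer than $n+1$ points, as one can repeat $z_0$ with the zero function.

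\begin{cor}\label{cor:key}
Let $0\ne f\in M^!_{-2r}$ have real Fourier coefficients, and let $n\in\Nb$. There is a constant $D_2$ with the following property. Let $(z_i,w_i)$ be at most $n$ distinct big CM points of the same type $(d_1,d_2)$ with $|d_1|>D_2$, and let $c_i\in\Rb$ be not all zero. Then, with $K=\Qb(\sqrt{d_1})$, the function
$$
\tau\longmapsto\sum_ic_i\,G_{r+1,f}(\tau z_i,w_i)
$$
is non-constant on $\Cc_K^4$.
\end{cor}

\begin{proof}
There are no non-zero holomorphic forms of negative weight, so $T_f\ne0$. Number the points so that $c_0\ne0$. The functions $\Psi_i=c_iG_{r+1}(\cdot,T_f[w_i])$ are of the form \eqref{eq:family}, with $M$ and $R$ depending only on $f$. If the sum were constant, Proposition \ref{prop:main} would give
$$
\sum_{i\in S}c_i\,G_{r+1}(g_iz,T_f[w_i])=0.
$$
An index $i\in S$ with $\deg g_i=1$ has $z_i=z_0$. If also $w_i=w_0$, then $i=0$, since the points are distinct. Lemma \ref{lemma:average} then yields $c_0=0$, a contradiction.
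\end{proof}

\section{Proofs of Theorems}\label{sec:pfs}

We first record how a single linear relation spreads over a Galois orbit.

\begin{lemma}\label{lemma:spread}
Let $G_1,\dots,G_m$ be functions of the form \eqref{eq:Gf} attached to forms with integral coefficients. Let $P_1,\dots,P_m$ be big CM points, and let $c_1,\dots,c_m$ be real algebraic numbers with $\sum_ic_iG_i(P_i)\in\Qbar$. Then
$$
\sum_ic_i\big(G_i(\sigma P_i)+G_i(\sigma\iota P_i)\big)=0
$$
for every $\sigma\in\Gal(\Qbar/\Qb)$ that is trivial on the CM fields of all the coordinates.
\end{lemma}

\begin{proof}
By Theorem \ref{thm:Li}, there are real algebraic numbers $\lambda_i$, and elements $\alpha_i$ of the composita of ring class fields, such that $G_i(\sigma P_i)=\lambda_i\log|\sigma\alpha_i|$ for all such $\sigma$. Put $\beta_i=\alpha_i\bar\alpha_i>0$. Then \eqref{eq:baker} gives $\sum_ic_i\lambda_i\otimes\beta_i=0$, and hence $\sum_ic_i\lambda_i\log|\sigma\beta_i|=0$.

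Complex conjugation inverts $\sigma$ on each ring class field, so $|\sigma\bar\alpha_i|=|\sigma^{-1}\alpha_i|$. Therefore
$$
\lambda_i\log|\sigma\beta_i|=G_i(\sigma P_i)+G_i(\sigma^{-1}P_i).
$$
Finally, $G_i(\sigma^{-1}P_i)=G_i(\iota\sigma^{-1}P_i)=G_i(\sigma\iota P_i)$ by \eqref{eq:dihedral}.
\end{proof}

In the next three subsections, we write $G=G_{r+1,f}$. As $G$ is symmetric, we assume in the proofs of Theorems \ref{thm:orbit}--\ref{thm:char} that $|d_1|\ge|d_2|$, and put $K=\Qb(\sqrt{d_1})$. Any bound on $|d_1|$ then leaves only finitely many points.

\subsection{Proof of Theorem \ref{thm:orbit}}
Suppose $\sum_ic_iG(P_i)\in\Qbar$ with $c_i\in\Qbar$ not all zero. Passing to the real or the imaginary part, we may assume that the $c_i$ are real. Write $P_i=(z_i,w_i)$. Lemmas \ref{lemma:spread} and \ref{lemma:galois} give
$$
\sum_ic_i\big(G(\tau z_i,w_i)+G(\tau\iota z_i,\iota w_i)\big)=0\qquad\text{for all }\tau\in\Cc_K^4.
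$$
The sets $\{P_i,\iota P_i\}$ are pairwise disjoint. So the coefficients remain not all zero after equal points are merged. Corollary \ref{cor:key}, applied with $2n$ in place of $n$, now bounds $|d_1|$, and with it $d_1d_2$. \qed

\subsection{Proof of Theorem \ref{thm:field}}
Let $P=(z,w)$, and suppose that $E(\alpha)\ne H$. Then $\alpha$ is fixed by some $\sigma\ne1$ in $\Gal(H/E)$. We have $\sigma P\ne P$, since $H=E(j(z),j(w))$. By \eqref{eq:Li}, we have $G(\sigma'\sigma P)=G(\sigma'P)$ for all $\sigma'\in\Gal(H/E)$. Lemma \ref{lemma:galois} turns this into
$$
G(\tau\sigma z,\sigma w)-G(\tau z,w)=0\qquad\text{for all }\tau\in\Cc_K^4.
$$
Corollary \ref{cor:key} with $n=2$ bounds $|d_1|$ in terms of $f$. \qed

\subsection{Proof of Theorem \ref{thm:char} and Corollary \ref{cor:mazur}}
Put $A=\Cl(d_1)\times\Cl(d_2)$, and suppose that \eqref{eq:char} is algebraic. By Theorem \ref{thm:Li}, there are positive algebraic numbers $\beta_\sigma$ with $(d_1d_2)^{r/2}G(\sigma P)=\log\beta_\sigma$ for $\sigma\in A$. Then \eqref{eq:baker} gives $\sum_\sigma\chi(\sigma)\otimes\beta_\sigma=0$. Letting $\Gal(\Qbar/\Qb)$ act on the first factor, we see that \eqref{eq:char} vanishes for every conjugate of $\chi$.

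These conjugates are precisely the faithful characters of the cyclic group $A/\ker\chi$. Hence the function
$$
\varphi(\sigma):=\sum_{\delta\in\ker\chi}G(\sigma\delta P)
$$
is a linear combination of non-faithful characters of $A/\ker\chi$. For each prime $q$ dividing the order of $\chi$, choose $\sigma_q\in A$ whose image in $A/\ker\chi$ has order $q$. Every non-faithful character is trivial on some $\sigma_q$, so $\varphi$ is annihilated by the difference operator $\prod_q(1-\sigma_q)$. Expanding the product, we obtain
$$
\sum_{\delta\in\Delta}\epsilon_\delta\,G(\sigma\delta P)=0\qquad\text{for all }\sigma\in A,
$$
where $\epsilon_\delta=\pm1$ and $\Delta\subset A$ consists of $2^{\omega(\chi)}\#\ker\chi\le n$ distinct elements. Taking $\sigma\in\Cl(d_1)\times\{1\}$ and applying Corollary \ref{cor:key} bounds $|d_1|$. This proves the theorem.

For the corollary, let $a\ge3$. The kernel of $\Cl(dp^{2a})\to\Cl(dp^4)$ is a quotient of two local unit groups at $p$, and the $p$-adic logarithm shows that it is cyclic of order $p^{a-2}$. Its subgroup of order $p$ is the kernel of the map to $\Cl(dp^{2a-2})$. A character $\chi$ as in the corollary is therefore faithful on this cyclic group. So $\#\ker\chi\le h:=\#\Cl(dp^4)\,\#\Cl(d_2)$, and every prime dividing the order of $\chi$ divides $ph$. Thus Theorem \ref{thm:char} applies with an $n$ independent of $a$. \qed

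\subsection{Proof of Theorem \ref{thm:general}}
Write $G_l=G_{r_l+1,f_l}$, and suppose that $\sum_{i,l}c_{i,l}G_l(P_i)\in\Qbar$ with $c_{i,l}\in\Qbar$ not all zero. As before, we may take the $c_{i,l}$ real. Discard the points $P_i=(z_i,w_i)$ for which all $c_{i,l}$ vanish. After renumbering and interchanging coordinates, we can arrange the following.
\begin{itemize}
\item The discriminant of $z_1$ is maximal in absolute value among those of all the coordinates. Let $K$ be its CM field.
\item For $i\le n'$, the point $z_i$ has CM by $K$. No other coordinate does.
\end{itemize}
For $i\le n'$, put $T_{i,r}:=\sum_{r_l=r}c_{i,l}T_{f_l}$ and
$$
\Psi_i^+:=\sum_rG_{r+1}(\cdot,T_{i,r}[w_i]),\qquad\Psi_i^-:=\sum_rG_{r+1}(\cdot,T_{i,r}[\iota w_i]).
$$
We attach $\Psi_i^+$ to the point $P_i$ and $\Psi_i^-$ to the point $\iota P_i$. These functions are of the form \eqref{eq:family}, with $M$ and $R$ depending only on the $f_l$. Let $M_0$ be the largest pole order of the $f_l$, and set
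$$
B_0:=B(4n+2,M),\qquad B:=(B_0M_0)^{4n},\qquad e:=4^n.
$$

By Lemmas \ref{lemma:spread} and \ref{lemma:galois}, the sum $\sum_{i\le n'}\big(\Psi_i^+(\tau z_i)+\Psi_i^-(\tau\iota z_i)\big)$ is independent of $\tau\in\Cc_K^e$. If $D_0$ is large, Proposition \ref{prop:main} gives a vanishing sum of terms $\Psi_i^\pm\circ g$ with $g\in\Gc^+$ and $\deg g\le B_0$. Each $\Psi_i^\pm$ occurs in it at most once, and $\Psi_1^+$ occurs with $g=1$. Moreover, the first coordinate of each point attached to a term is linked to $z_1$ by an isogeny of degree at most $B_0$.

Join two terms of this sum if they have a common pole. An element of $\Ec$ without poles is zero, so the terms in the connected component of $\Psi_1^+$ already add up to zero. Every pole of a term is linked to the second coordinate of the attached point by an isogeny of degree at most $B_0M_0$. As there are at most $2n$ terms, all second coordinates in this component are linked to $w_1$ by isogenies of degree at most $B$. Since no other $P_i$ is $B$-related to $P_1$, only the index $i=1$ occurs in the component. We are left with
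\begin{equation}\label{eq:last}
\Psi_1^+=0\qquad\text{or}\qquad\Psi_1^++\Psi_1^-\circ g=0.
\end{equation}

The $f_l$ are linearly independent, and $f\mapsto T_f$ is injective in each weight. Hence $T_{1,r}\ne0$ for some $r$. Take the component of \eqref{eq:last} in $\Ec_r$, and apply Lemma \ref{lemma:average} with $T=T_{1,r}$ and $w=w_1$. It says that a non-empty sum of coefficients equal to $1$ is zero. This contradiction completes the proof. \qed

\end{document}
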